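\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}{Example}

\newcommand{\Ot}{\widetilde O}
\newcommand{\ce}{\mathit{ce}}
\newcommand{\reach}{\mathrm{reach}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Tie}{\textsc{Join}}

\title{Allowed edges of general graphs in near-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An edge of a graph is \emph{allowed} if it belongs to some maximum matching. Once one maximum matching is known, the allowed edges of a bipartite graph can be found in linear time. For general graphs with $n$ vertices and $m$ edges, the best bounds have been $O(nm)$ and, with randomization, the cost of multiplying two $n\times n$ matrices.

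We give a randomized algorithm that takes $m\log^{O(1)}n$ time. Within the same bound it (a) finds the elementary components, (b) computes their Kotzig--Lov\'asz partitions, and (c) recognizes matching covered graphs, bicritical graphs and bricks. Parts of the algorithm resemble two devices from McKinley's proof nets for classical logic: contiguous empires and default attachments.
\end{abstract}

\section{Introduction}

Matching theory asks whether a graph has a perfect matching, and also how its perfect matchings fit together. The first question of the second kind is which edges they use at all. The structure theory of Kotzig and Lov\'asz starts from the answer~\cite{LP}, and the same question is the filtering problem for matching constraints in constraint programming~\cite{Reg94,Reg99}.

For bipartite graphs, the question reduces to strongly connected components as soon as one matching is known. For general graphs the fastest methods known to us are matrix inversion, introduced for this purpose by Rabin and Vazirani in 1989~\cite{RV,Che}, and repeated blossom searches, which take $O(nm)$ time~\cite{Reg99,CC}. On sparse graphs both need at least quadratic time. A maximum matching itself can be found in $O(m\sqrt n)$ time~\cite{MV}, and by a recent randomized algorithm in $m^{1+o(1)}$ time~\cite{OAI}. To our knowledge it has remained open whether the allowed edges can be found as quickly. We show that they can.

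\begin{theorem}\label{thm:main}
There is a randomized algorithm which, given a graph and a maximum matching of it, finds all the allowed edges in $m\log^{O(1)}n$ time with high probability.
\end{theorem}

With~\cite{OAI}, the total time is $m^{1+o(1)}$ when no matching is supplied.

The method has a parallel in proof theory. Switching cycles in proof nets with the Mix rule correspond to alternating cycles in graphs~\cite{Ret,Ngu}. McKinley~\cite{McK} handles Mix by passing to the \emph{contiguous empire} of a node, the largest subnet rooted at that node in which everything is reached from it by a switching path. He also avoids searching for the attachments of weakenings by giving each a \emph{default attachment}. Both have analogues here. We work inside the contiguous empire of a matching edge, where every vertex has a default alternating path to the root. These paths attach the unprocessed part of the graph to the processed part, and they never need to be recomputed. To choose the root, we use an antisymmetry property like that of the kingdom ordering~\cite{Bel,McK}.

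No theorem about proof nets is needed below. In a graph, the contiguous empire is a Gallai--Edmonds component; we borrow McKinley's terms for it and for the attachments. Our debts to the algorithmic literature are noted where they arise.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:existing} reviews the existing algorithms. Section~\ref{sec:empires} introduces contiguous empires and default paths. The next two sections contain the main construction: Section~\ref{sec:layouts} describes a procedure that finds barriers inside a contiguous empire, and Section~\ref{sec:time} implements it in near-linear time. Section~\ref{sec:general} deduces Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

Graphs are simple, and the input has no isolated vertices. We use a word RAM. The notation $\Ot$ hides powers of $\log n$, and \emph{with high probability} means with probability at least $1-n^{-c}$ for any chosen constant $c$. In both, $n$ is the order of the original input, even when we work on a subgraph.

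\subsection{Matchings and barriers}

Until Section~\ref{sec:proof}, $G$ has a perfect matching $M$. An edge of $M$ is a \emph{pair}, the mate of $v$ is $\bar v$, and a vertex set is \emph{closed} if it is a union of pairs. A graph is \emph{factor-critical} if deleting any one vertex leaves a graph with a perfect matching.

For any vertex set $Y$, the graph $G-Y$ has at most $|Y|$ odd components, and their number has the parity of $|Y|$. If there are exactly $|Y|$, then $Y$ is a \emph{barrier}. Every perfect matching then matches $Y$ to the odd components, with one edge for each. We call the pair that joins an odd component to $Y$ its \emph{door}. We use two standard facts~\cite{LP}.
\begin{itemize}
\item[(B1)] If $Y$ is a barrier, no allowed edge lies inside $Y$ or joins $Y$ to an even component of $G-Y$. An edge inside an even component is allowed in $G$ if and only if it is allowed in that component.
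\item[(B2)] The graph $G-u-v$ has a perfect matching if and only if no barrier contains both $u$ and $v$. (This follows from Tutte's theorem.)
\end{itemize}

Paths have no repeated vertices. An \emph{outward path} from $q$ is an alternating path that starts at $q$ and whose first edge, if any, is not a pair. Its \emph{even vertices} are those at even distance from $q$ along it.

\begin{lemma}\label{lem:oneway}
Let $Y$ be a barrier, $K$ a component of $G-Y$, and $Q$ an outward path from a vertex of $K$. If $K$ is odd, assume that $Q$ does not use its door. Then no even vertex of $Q$ lies in $Y$. Every other component that $Q$ meets is odd and is entered through its door, and $Q$ does not return to $K$ after leaving it.
\end{lemma}
\begin{proof}
The path can leave $K$ only by an edge outside $M$, so it arrives in $Y$ at an odd position. Its next edge is the door of an odd component other than $K$. It cannot use that door again, so the argument repeats.
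\end{proof}

\subsection{Standard tools}

We use the following results.
\begin{itemize}
\item The dominator tree of a rooted digraph can be computed in near-linear time~\cite{LT}.
\item A spanning forest can be maintained under edge deletions in $\Ot(1)$ amortized time per deletion, with the Euler tour of each tree held in a balanced search tree~\cite{HLT}.
\item In a rooted forest one can mark a vertex, find its nearest marked ancestor, or find its $j$th ancestor, each in $\Ot(1)$ time~\cite{ST}.
\item Sequences held in persistent balanced trees can be split, reversed, concatenated and indexed in $\Ot(1)$ time~\cite{DSST}.
\end{itemize}

\section{Existing algorithms for allowed edges}\label{sec:existing}

Three approaches have been used. Each meets a different obstacle.

\subsection{Strongly connected components}

An edge outside $M$ is allowed exactly when it lies on an alternating cycle. In a bipartite graph these are the directed cycles of a suitable orientation, which gives a linear-time algorithm~\cite{Reg94,Tas}.

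\subsubsection{Closed walks are not cycles}
Join two triangles by an edge. The resulting graph has a unique perfect matching, yet every edge lies on a closed alternating walk. Gabow, Kaplan and Tarjan~\cite{GKT} overcome this when a single alternating cycle is wanted. Their linear-time algorithm does not identify all the edges that lie on such cycles.

\subsection{Matrix inversion}

The inverse of a random Tutte matrix shows, for all $u$ and $v$ at once, whether $G-u-v$ has a perfect matching~\cite{RV}. Cheriyan~\cite{Che} extracts the canonical partition and other structure from it.

\subsubsection{The inverse is dense}
The method computes $n^2$ entries, however sparse the graph may be.

\subsection{Ears and the canonical partition}

The \emph{elementary components} of $G$ are the components of the graph formed by its allowed edges, and $G$ is \emph{elementary} if there is only one. The maximal barriers of an elementary graph partition its vertices. This is the \emph{canonical partition} of Kotzig and Lov\'asz~\cite{LP}. The closest predecessor of our algorithm is that of Carvalho and Cheriyan~\cite{CC}, which grows a subgraph by ears while refining its canonical partition, in $O(nm)$ time. Kita~\cite{Kit} computes a partial order on the elementary components within the same bound.

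\subsubsection{Each refinement costs a search of the graph}
There can be linearly many refinements. We also grow a subgraph by ears, but we charge each refinement only to the smaller classes that it creates.

\section{Contiguous empires}\label{sec:empires}

\begin{definition}
Let $e$ be a pair. An \emph{$e$-path} is an outward path from one end of $e$ that avoids the other end. A closed set $S\supseteq e$ is \emph{contiguous} with respect to $e$ if each of its vertices is an even vertex of an $e$-path inside $S$. A union of such sets is again one. The largest is the \emph{contiguous empire} $\ce(e)$. We write $\reach(e)$ for the set of all vertices on $e$-paths.
\end{definition}

Contracting $e$ leaves a maximum matching that misses just one vertex. Edmonds's search from that vertex gives the following form of the Gallai--Edmonds theorem~\cite{Edm,Gab,LP}.

\begin{theorem}[Edmonds, Gallai]\label{thm:search}
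The set $\reach(e)$ is a disjoint union of sets $R,K_1,\dots,K_j$ and $A=\{a_1,\dots,a_j\}$ with these properties.
\begin{enumerate}
\item $R=\ce(e)$, and each $G[K_i]$ is factor-critical and contains $\bar a_i$.
\item Every edge leaving $R$ or some $K_i$ ends in $A$.
\item Every vertex of $R$ or of some $K_i$ is an even vertex of an $e$-path.
\end{enumerate}
These sets can be found in time $\Ot(\sum_{v\in\reach(e)}\deg v)$.
\end{theorem}

In particular, $A$ is a barrier with odd components $K_1,\dots,K_j$.

Inside a contiguous empire, paths to the root can be chosen consistently. The next lemma is the usual ear decomposition of a factor-critical graph~\cite{LP}, with a bound on the time.

\begin{lemma}[Default paths]\label{lem:default}
Suppose that $V(G)$ is contiguous with respect to $e$. In $\Ot(m)$ time one can compute a map $p:V(G)\setminus e\to V(G)$ such that, for each $w\notin e$, the sequence
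\[ w,\ \bar w,\ p(w),\ \overline{p(w)},\ p^2(w),\ \dots \]
is an alternating path ending in $e$.
\end{lemma}
\begin{proof}
Edmonds's search gives each $w\notin e$ an alternating path $P(w)$ to $e$ that begins with the pair at $w$. In Gabow's labelling~\cite{Gab}, $P(w)$ takes one of two forms. It is either $w,\bar w$ followed by an earlier path, or the reversed initial segment of an earlier path $P(x)$ followed by an earlier path $P(y)$. In the second case $P(\bar w)$ is a final segment of $P(x)$, so stored lengths determine where to cut. All the paths can therefore be kept as persistent sequences.

Start with $S=e$. While $S\ne V(G)$, choose an edge $av_1$ with $a\in S$ and $v_1\notin S$, and follow $P(v_1)$ until it first meets $S$. This gives $a,v_1,w_1,\dots,v_k,w_k,b$, where $w_i=\bar v_i$ and possibly $b=a$. Put $p(v_i)=v_{i+1}$ and $p(w_i)=w_{i-1}$, with $v_{k+1}=b$ and $w_0=a$, and add the new vertices to $S$. The sequence from a new vertex runs to $a$ or $b$ and then continues inside the old $S$. It is therefore a path.
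\end{proof}

We call this sequence the \emph{default path} of $w$. If $H\supseteq e$ is closed and $w\notin H$, the first vertex of $H$ on the default path is the \emph{foot} of $w$. It serves as the default attachment of $w$ to $H$.

\section{Layouts}\label{sec:layouts}

In this section and the next, $V(G)$ is contiguous with respect to a fixed pair $e$, so $G$ is connected. We grow a closed set $H$ and maintain candidates for the barriers that meet it.

\begin{definition}
A \emph{layout} consists of:
\begin{itemize}
\item a closed set $H\supseteq e$;
\item a set of \emph{inserted} edges of $G[H]$, which connects $H$ and includes its pairs;
\item a partition of $H$ into \emph{classes}, none of which contains a pair;
\item for each class $X$, a partition of $H\setminus X$ into \emph{cells} $C(x)$, one for each $x\in X$, such that $\bar x\in C(x)$ and $C(x)\setminus\{\bar x\}$ is closed.
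\end{itemize}
The digraph $D_X$ on $X$ has an arc $x\to x'$ for each inserted edge between $C(x)$ and $x'$. For each class $X$ we require:
\begin{itemize}
\item[(L1)] an inserted edge with both ends outside $X$ lies inside one cell of $X$;
\item[(L2)] $D_X$ is strongly connected.
\end{itemize}
The layout is \emph{sound} if, for every barrier $Y$ of $G$ that meets $H$:
\begin{itemize}
\item[(S1)] $Y\cap H$ is contained in one class $X$;
\item[(S2)] each cell of that class lies in one component of $G-Y$;
\item[(S3)] each component of $G-Y$ that meets $H$ is odd, and its door lies in $H$.
\end{itemize}
\end{definition}

Cells have odd size. The \emph{initial layout} has $H=e$ and two singleton classes, and it is sound. Every layout below is sound.

An \emph{ear} is an outward path
\[ a,\ v_1,\ w_1,\ \dots,\ v_k,\ w_k,\ b \qquad (k\ge1,\ w_i=\bar v_i), \]
whose ends lie in different classes and whose inner vertices lie outside $H$. A \emph{tower} is a component of $G-H$, and its \emph{attachments} are the edges joining it to $H$. A tower is \emph{mixed} if its neighbours in $H$ do not all lie in one class.

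\begin{definition}
Vertices $a,b\in H$ are \emph{tied} if they lie in one component of $G-Y$ whenever $Y$ is a barrier that meets $H$ in a class containing neither $a$ nor $b$.
\end{definition}

\begin{lemma}\label{lem:tied}
Two vertices $a,b\in H$ are tied in each of these cases: (i) they are adjacent; (ii) they are the ends of an ear; (iii) they are neighbours of the same tower, and that tower is not mixed.
\end{lemma}
\begin{proof}
Let $Y$ be as in the definition. Case (i) is immediate.

In case (ii), the components of $a$ and $b$ have their doors in $H$ by (S3), so the ear uses neither door. By Lemma~\ref{lem:oneway}, if the ear left the component of $a$ it could never reach $b$. So the whole ear lies in one component.

In case (iii), no neighbour of the tower lies in $Y$. Let $w$ be a vertex of the tower. Its default path, read backwards from its foot, is an outward path that has $w$ as an even vertex and uses no pair in $H$. By (S3) and Lemma~\ref{lem:oneway}, $w\notin Y$. So the tower connects $a$ to $b$ in $G-Y$.
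\end{proof}

\begin{example}
Take the cycle $z,c,d,r$ with pairs $zr$ and $cd$, as a layout with classes $\{z,d\}$ and $\{r,c\}$. Let the rest of $G$ be a pair $fg$ and edges $zf$ and $gd$. This tower is not mixed, and no ear passes through it. It nevertheless ties $z$ to $d$, which lie in different cells of $\{r,c\}$. That class must be split, and indeed $G-r-c$ has a perfect matching.
\end{example}

\subsection{Splitting a class}

Let $a$ and $b$ be tied. A class $X$ \emph{separates} them if $a\in C(s)$ and $b\in C(t)$ for distinct $s,t\in X$. In that case, say that $x'$ \emph{guards} $x$ if every directed path in $D_X$ from $x$ to $\{s,t\}$ contains $x'$. This is domination in the reverse of $D_X$, with a new root joined to $s$ and $t$. A \emph{top} is a vertex guarded only by itself. Guarding is transitive, each vertex is guarded by exactly one top, and $s$ and $t$ are tops.

To \emph{split} $X$, replace it by one class for each top $x_0$, namely the set $X'$ of vertices that $x_0$ guards. Each $x\in X'\setminus\{x_0\}$ retains its cell. The new cell of $x_0$, called the \emph{merged cell}, is
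\[ (X\setminus X')\ \cup\bigcup_{x\in (X\setminus X')\cup\{x_0\}}C(x). \]

\begin{proposition}\label{prop:split}
Splitting gives a sound layout, in which no new class separates $a$ and $b$. If two vertices lay in one cell of $X$, or both lay in $X$, then they share a cell of each new class that contains neither.
\end{proposition}
\begin{proof}
Fix a new class $X'$ with top $x_0$. No arc goes from $X'\setminus\{x_0\}$ to $X\setminus X'$, since its head would have a path to $\{s,t\}$ avoiding $x_0$. So no inserted edge joins a retained cell to $X\setminus X'$, and (L1) follows.

For (L2), let $x\in X'\setminus\{x_0\}$. A path from $x$ to $\{s,t\}$ stays in $X'$ until it reaches $x_0$. Conversely, take a path in $D_X$ from $x_0$ to $x$. The arc by which it last enters $X'\setminus\{x_0\}$ becomes an arc from $x_0$ in $D_{X'}$. So $D_{X'}$ is strongly connected.

Since $s$ and $t$ are tops, $a$ and $b$ lie in the merged cell. The last assertion is immediate from the definition.

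It remains to check (S1) and (S2) for a barrier $Y$ with $\emptyset\ne Y_0=Y\cap H\subseteq X$. By (S2), each old cell $C(x)$ lies in a component $K(x)$ of $G-Y$. If $x\notin Y$, then $x$ lies there too, being adjacent to $\bar x$. By (S3), $K(x)=K(y)$ for exactly one $y\in Y_0$, which we call $\varphi(x)$. Thus $\varphi$ fixes $Y_0$, and $\varphi(x)=\varphi(x')$ for every arc $x\to x'$ with $x'\notin Y$. As $a$ and $b$ are tied, $\varphi(s)=\varphi(t)$. Call this vertex $y_0$. We obtain:
\begin{quote}
$(*)$ if a path from $x$ to $\{s,t\}$ has no vertex of $Y$ after its first, then $\varphi(x)=y_0$.
\end{quote}
Take any path from a vertex of $Y_0$ to $\{s,t\}$. By $(*)$, its last vertex in $Y$ is $y_0$. So $y_0$ guards all of $Y_0$, and $Y_0$ lies in one new class $X'$. This is (S1).

Let $x_0$ be the top of $X'$. Each $x\in(X\setminus X')\cup\{x_0\}$ has a path to $\{s,t\}$ that does not contain $x_0$ after its first vertex. Such a path contains no vertex of $X'$ after its first. By $(*)$, $\varphi(x)=y_0$. The merged cell therefore lies in $K(y_0)$, which gives (S2).
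\end{proof}

For tied vertices $a$ and $b$, the operation $\Tie(a,b)$ splits every class that separates them. It does not change the classes of $a$ and $b$, so they remain tied throughout. After $\Tie(a,b)$, an edge $ab$ can be inserted without violating (L1).

\subsection{Adding an ear}

Consider an ear with ends in the classes $X_a$ and $X_b$, and suppose that $\Tie(a,b)$ has been performed. To \emph{add} the ear, insert its edges and make three changes.
\begin{itemize}
\item Put each $w_i$ in $X_a$, with cell $\{v_i\}$.
\item Put each $v_i$ in $X_b$, with cell $\{w_i\}$.
\item For every other class, put all the new vertices in the cell that contains $a$ and $b$.
\end{itemize}

\begin{proposition}\label{prop:ear}
Adding an ear gives a sound layout.
\end{proposition}
\begin{proof}
Each edge of the ear has one end in each of the two enlarged classes, and lies inside a cell of every other class. This gives (L1). The digraph of $X_a$ gains a path from the vertex whose cell contains $b$, through $w_k,\dots,w_1$, to $a$. The same holds symmetrically for $X_b$. This gives (L2).

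Let $Y$ be a barrier, and let $H$ denote the old set. There are three cases.

\emph{$Y$ meets $H$ in a class other than $X_a$ and $X_b$.} By the proof of Lemma~\ref{lem:tied}(ii), the ear lies in the component of $a$ in $G-Y$. So (S1)--(S3) persist.

\emph{$Y$ meets $H$ in $X_a$} (the case of $X_b$ is symmetric). By (S3), Lemma~\ref{lem:oneway} applies to the ear read from $b$. The new vertices of $Y$ are among the $w_i$, and every newly met component is odd and has its door on the ear. The new cells of $X_a$ are singletons outside $Y$. So (S1)--(S3) persist.

\emph{$Y$ misses $H$ but meets the ear.} Being connected, $H$ lies in one component $K$ of $G-Y$. The ear leaves $K$ and returns, so by Lemma~\ref{lem:oneway}, $K$ is odd and the ear uses its door. By symmetry, assume that the ear read from $b$ passes through the door into $K$. Apply the lemma to the parts before and after the door. The part after it stays in $K$. In the part before it, the vertices of $Y$ are among the $w_i$, and each other component is entered through its door. This gives (S1), with class $X_a$, and (S3). The old cells of $X_a$ lie in $K$ and the new ones are singletons, which gives (S2).
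\end{proof}

Default paths supply the ears.

\begin{lemma}\label{lem:findear}
Every mixed tower contains the inner vertices of an ear.
\end{lemma}
\begin{proof}
Colour each vertex of the tower by the class of its foot. Choose attachments $au$ and $bv$, with $a,b\in H$ in different classes. If the colour of $u$ is not the class of $a$, then $a$ followed by the default path from $u$ to its foot is an ear. The same applies to $v$ and $b$.

Otherwise $u$ and $v$ have different colours, so some adjacent vertices $w,w'$ of the tower have different colours. Follow their default paths backwards from the two feet, advancing each by one pair in turn. If no pair is met twice, the two paths and the edge $ww'$ form an ear. Otherwise stop at the first pair met twice. The paths traverse it in opposite directions, since otherwise they would have the same foot. Their portions from the feet up to and including that pair form an ear.
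\end{proof}

\subsection{Completing a layout}

Start from the initial layout. Each attachment is \emph{unchecked} when it first appears. Repeatedly perform the first applicable step below, and stop when neither applies.
\begin{enumerate}
\item If a tower is mixed, find an ear through it, call $\Tie$ on its ends, and add it. Then, for each edge of $G[H]$ that is not yet inserted, call $\Tie$ on its ends and insert it.
\item If an attachment is unchecked, let $a$ be its end in $H$. If the same tower has a checked attachment, with end $b$ in $H$, call $\Tie(a,b)$. In either case, mark the unchecked attachment as checked.
\end{enumerate}
Lemma~\ref{lem:tied} justifies each call. There are $O(m)$ calls to $\Tie$ and fewer than $n$ splits.

\begin{theorem}\label{thm:complete}
When the procedure stops:
\begin{enumerate}
\item every class is a barrier of $G$, and no barrier meets two classes;
\item every tower is an even component of $G-X$ for some class $X$;
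\item an edge with an end in $H$ is allowed if and only if it joins two different classes.
\end{enumerate}
\end{theorem}
\begin{proof}
The procedure maintains the following invariant. If two checked attachments of one tower have their ends in the same class, then those ends share a cell of every other class. Splits preserve this by the last assertion of Proposition~\ref{prop:split}. Ears only enlarge or create cells, and only break up towers. In step~2 the tower is not mixed, and $\Tie$ does not split its class. Afterwards $a$ shares a cell of every other class with $b$, and hence with the ends of all the checked attachments of that tower.

At the end, no tower is mixed, every attachment is checked, and every edge of $G[H]$ is inserted. Towers are closed, so they have even size, which proves~2.

Fix a class $X$. Each tower has all its neighbours in $X$ or all in one cell of $X$. Enlarge each cell by the towers adjacent to it. By (L1), this gives $|X|$ disjoint odd sets with no edges leaving them except to $X$. So $X$ is a barrier. Together with (S1), this proves~1. Item~3 follows from (B1) and (B2).
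\end{proof}

\section{Completing a layout in near-linear time}\label{sec:time}

Define the \emph{weight} of a vertex set by $\wt(S)=\sum_{v\in S}\deg_G v$. Classes have names in $\{1,\dots,n\}$. When a class is split, a heaviest part keeps its name. We store the weight and members of each class, and the outdegree of each vertex in its digraph $D_X$. The arcs themselves are not stored.

\subsection{Locating cells}

Maintain a spanning tree $T$ of $H$ made of inserted edges. It begins as $e$, and each ear contributes all its edges except the last. Every edge of $T$ joins two different classes. Keep an Euler tour of $T$ in a balanced search tree, and store for each vertex one position at which the tour visits it. Adding a leaf inserts two consecutive entries.

Give each cell an independent random \emph{label} of $O(\log n)$ bits, and write $\oplus$ for exclusive or. The use of such labels to detect cuts is familiar from dynamic connectivity~\cite{KKM}. A tour entry for an edge $xv$ carries two \emph{records}. One belongs to the class of $x$ and holds the identity and label of the cell of that class containing $v$. The other is defined symmetrically.

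Form a balanced binary tree whose leaves are the class names. At each of its nodes, keep the records of all the classes below that node in a search tree ordered by tour position, with partial $\oplus$-sums of labels. A record can be inserted, removed or changed in $\Ot(1)$ time.

\begin{lemma}\label{lem:locate}
The following queries take $\Ot(1)$ time, and all answers are correct with high probability.
\begin{enumerate}
\item Given a class $X$ and $v\in H\setminus X$, find the $x$ with $v\in C(x)$.
\item Given $a,b\in H$, find a class that separates them, or report that there is none.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first query, take the last entry before the position of $v$, cyclically, that has a record of $X$. It leads from $X$ to a vertex joined to $v$ in $T-X$. By (L1), its record names the cell of $v$.

For the second, let $X$ contain neither $a$ nor $b$. Sum the labels in the records of $X$ between the positions of $a$ and $b$. Edges off the $a$--$b$ path in $T$ occur an even number of times and cancel. By (L1), each maximal part of that path outside $X$ lies in one cell. Its label occurs twice, unless the part is the first or the last. The sum is therefore the $\oplus$ of the labels of the cells of $a$ and $b$.

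At any node of the tree of names we can compute the total of these sums, removing the contributions of the classes of $a$ and $b$. The total is zero if no class below the node separates $a$ and $b$, and is uniformly random otherwise. Descend through nodes with nonzero totals. Until a test wrongly gives zero, the execution is independent of the labels. A union bound over the polynomially many tests completes the proof.
\end{proof}

\subsection{Splitting locally}

We next compute a split without examining its heaviest part. Finding a small cut by reversing a path is due to Chechik et al.~\cite{CHILP}, and choosing that path by a random edge is due to Forster et al.~\cite{FNYSY}.

\begin{lemma}\label{lem:local}
Suppose that splitting $X$ gives a heaviest class of weight $\wt(X)-\mu$. With high probability, in $\Ot(\mu)$ time we can find all the tops and list all the new classes except a heaviest one.
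\end{lemma}
\begin{proof}
Define an auxiliary digraph with a source $\sigma$ and two nodes $x^-,x^+$ for each $x\in X$. It has arcs $\sigma\to s^-$, $\sigma\to t^-$ and $x^-\to x^+$. Each edge $xv$ of $G$ gives one further arc out of $x^+$. This arc goes to $y^-$ if the edge is inserted and $v\in C(y)$, and is a loop otherwise. By Lemma~\ref{lem:locate}, each arc can be examined in $\Ot(1)$ time. By (L2), every node is reachable from $\sigma$.

A \emph{trial} with budget $\beta$ searches from $\sigma$ until it has examined $2\beta$ arcs. If the search finishes sooner, the trial succeeds. Otherwise it picks an examined arc uniformly at random, reverses the search-tree path from $\sigma$ to the tail of that arc, and searches again from $\sigma$. It succeeds if this second search finishes within $2\beta$ examinations. Make $O(\log n)$ independent trials for each of $\beta=1,2,4,\dots$, stopping at the first success.

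Let $X^*$ be a heaviest new class, with top $x^*$, and put
\[ L=\{\sigma,(x^*)^-\}\cup\{x^-,x^+:x\in X\setminus X^*\}. \]
No arc of $D_X$ leaves $X^*$ except from $x^*$, and neither $s$ nor $t$ lies in $X^*\setminus\{x^*\}$. So the only arc leaving $L$ is $(x^*)^-\to(x^*)^+$. Since $\mu\ge1$, at most $2\mu+3\le5\mu$ arcs have their tails in $L$. If $\beta\ge5\mu$, the chosen tail lies outside $L$ with probability at least $1/2$. After the reversal no arc then leaves $L$, and the trial succeeds. Thus, with high probability, we stop with $\beta=O(\mu)$.

Let $L'$ be the set reached by the successful search, and let $U=\{x:x^+\in L'\}$. Then $\wt(U)=O(\beta)$. If $U=X$, compute the dominator tree directly. Otherwise a path was reversed. It cannot have entered $L'$, since the reversed arc would leave $L'$. So exactly one arc of the original auxiliary digraph leaves $L'$. Let its head be $x_0^-$ or $x_0^+$.

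The set $U\cup\{x_0\}$ contains $s$, $t$ and every in-neighbour of $U$ in $D_X$. By (L2), $x_0\notin U$. It follows that $x_0$ guards every vertex outside $U$, and that all the tops lie in $U\cup\{x_0\}$.

Form a digraph on $U\cup\{x_0\}$. Take all the arcs of $D_X$ with heads in $U$, which we can list. Add an arc $x\to x_0$ whenever $x\in U$ has an arc to $X\setminus U$. We detect this by comparing the stored outdegree of $x$ with the number of listed arcs from $x$. A path that leaves $U$ must pass through $x_0$ before it returns to $U$ or reaches $\{s,t\}$. Conversely, each vertex outside $U$ has a path to $x_0$ that avoids $U$. So guarding on $U\cup\{x_0\}$ is the same in this digraph as in $D_X$.

Compute its dominator tree, and assign $X\setminus U$ to the class of $x_0$. Every other class lies in $U$ and is now listed. If the class of $x_0$ is not a heaviest class, then $\wt(X)=O(\beta)$, and we can list that class too.
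\end{proof}

\subsection{The total cost}

\begin{theorem}\label{thm:fast}
If $V(G)$ is contiguous with respect to $e$, a layout satisfying Theorem~\ref{thm:complete} can be computed in $\Ot(m)$ time with high probability.
\end{theorem}
\begin{proof}
\emph{Splits.} Consider the potential $\sum_X\wt(X)\log_2\wt(X)$. Ears increase it by $O(m\log n)$ in total. A split decreases it by at least $\mu$, since each part other than the heaviest has at most half the weight. So the values of $\mu$ sum to $O(m\log n)$.

After a split, scan the edges at the listed classes. Give those classes new names, fresh labels and new records, and recount their outdegrees. In the class $X^*$ that keeps its name, only the merged cell changes. Its outdegree is the sum of the old outdegrees of its constituent cells, less the inserted edges from those cells to $X\setminus X^*$, plus the inserted edges between $X\setminus X^*$ and $X^*$. The scan supplies both corrections. All this takes $\Ot(\mu)$ time.

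The merged cell of $X^*$ takes the identity and label of whichever constituent has so far received the most records. In this count we include deleted records and those of cells previously merged into it. Only the records of the other constituents are changed. The count attached to a record at least doubles whenever the record is changed, so this happens $O(\log n)$ times. Only $\Ot(m)$ records are ever created.

\emph{Towers.} Maintain a spanning forest of $G-H$ under deletions. For each tower, keep its attachments in a dictionary indexed by class, and keep lists of its checked and unchecked attachments. Keep global lists of the mixed towers and the unchecked attachments. When a deletion disconnects a tower, move the entries of the side with fewer vertices. When a vertex changes its class name, update its attachments. The total cost is $\Ot(m)$.

\emph{Ears.} Compute the default paths by Lemma~\ref{lem:default}, and regard $p$ as the parent map of a forest. Mark the vertices of $H$. A foot is then a nearest marked ancestor, so a colour can be found in $\Ot(1)$ time. To find $w$ and $w'$ in Lemma~\ref{lem:findear}, use binary search on the Euler tour of the tower between $u$ and $v$. Ancestor queries let us follow the default paths backwards from their feet. As the two traversals advance in turn, an ear with $k$ pairs is found in $\Ot(k)$ time. Adding it changes $O(k)$ records and outdegrees. The edges that newly lie in $G[H]$, and the new attachments, are found by scanning the new vertices.

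Finally, the $O(m)$ calls to $\Tie$ make one separation query each, plus one for each split. Inserting an edge updates at most two outdegrees, using Lemma~\ref{lem:locate}.
\end{proof}

\section{Allowed edges in general graphs}\label{sec:general}

Theorem~\ref{thm:fast} leaves the edges inside the towers undecided, and it assumes contiguity. We deal with both limitations by recursion from a random pair. Random pivots are used in a similar way for strongly connected components in~\cite{FHP}.

\subsection{The basic reduction}

An \emph{instance} is a closed set $W$, standing for the graph $G[W]$. Empires, paths and barriers below are taken in the current instance.

\begin{proposition}\label{prop:step}
Given an instance $W$ and a pair $e\subseteq W$, the following can be done in $\Ot(\wt(\reach(e)))$ time with high probability. We decide all the edges of $G[W]$ except those inside certain disjoint smaller instances, in which the same edges are allowed as in $G[W]$. One of these instances is $W\setminus\reach(e)$. Each of the others, which we call a \emph{tower of $e$},
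\begin{enumerate}
\item is connected and lies in $R\setminus e$ or in some $K_i$, in the notation of Theorem~\ref{thm:search};
\item is an even component of $G[W]-B$ for some barrier $B$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Theorem~\ref{thm:search}. The set $A$ is a barrier, and both $R$ and $W\setminus\reach(e)$ are unions of even components of $G[W]-A$. By (B1), these two sets can be treated separately, and an allowed edge at $A$ must go to some $K_i$.

Form a digraph on $\{1,\dots,j\}$ with an arc $i\to l$ when $K_i$ is adjacent to $a_l$. It has a loop at every vertex. A perfect matching assigns $A$ bijectively to the sets $K_i$. Conversely, any such assignment along edges extends to a perfect matching, because the $K_i$ are factor-critical. So an edge between $K_i$ and $a_l$ is allowed exactly when $i$ and $l$ lie in one strongly connected component.

Let $G_i$ consist of $G[K_i]$ and the vertex $a_i$, now joined to every vertex of $K_i$ that has an allowed edge to $A$. An edge inside $K_i$ is allowed in $G[W]$ exactly when it is allowed in $G_i$. Since $G[K_i]$ is factor-critical, $V(G_i)$ is contiguous with respect to the pair $a_i\bar a_i$.

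Apply Theorem~\ref{thm:fast} to $G[R]$ and to each $G_i$. This decides every remaining edge outside the resulting towers and $W\setminus\reach(e)$. By (B1), the towers can be treated as instances. Item~1 and the time bound are clear.

For item~2, let the tower $Z$ be an even component for the class $X$. If $Z$ comes from $G[R]$, take $B=X\cup A$.

Suppose that $Z$ comes from $G_i$. By (B2) and factor-criticality, the only barrier of $G_i$ containing $a_i$ is $\{a_i\}$, and it has no even component. So $a_i\notin X$. Let $A'$ consist of those $a_l$ for which $l$ is reachable from $i$ but is not in the strongly connected component of $i$. Put $B=X\cup A'$.

A component of $G_i-X$ that avoids $a_i$ has no allowed edge to $A$, so its neighbours in $G[W]$ lie in $B$. It is therefore a component of $G[W]-B$. This applies to $Z$ and to at least $|X|-1$ odd components. Each $K_l$ with $a_l\in A'$ is another odd component. Thus there are at least $|B|-1$ odd components, and by parity $B$ is a barrier.
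\end{proof}

The next lemma plays the part of antisymmetry in the kingdom ordering. It is also closely related to Kita's order on elementary components~\cite{Kit}.

\begin{lemma}\label{lem:anti}
Let $Z_e$ and $Z_f$ be intersecting towers of pairs $e$ and $f$ in the same instance. If $f\subseteq Z_e$, then $e\not\subseteq Z_f$.
\end{lemma}
\begin{proof}
Choose a barrier $B$ that has $Z_e$ as an even component. Every $f$-path starts in $Z_e$, so by Lemma~\ref{lem:oneway} none has an even vertex in $B$. By Theorem~\ref{thm:search} and Proposition~\ref{prop:step}, each vertex of $Z_f$ is an even vertex of an $f$-path. So $Z_f$ avoids $B$. As it is connected and meets $Z_e$, it is contained in $Z_e$. But $Z_e$ is disjoint from $e$.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First suppose that $M$ is perfect. Start with the instance $V(G)$. While a nonempty instance remains, choose one of its pairs uniformly at random and apply Proposition~\ref{prop:step}. Each instance keeps an array of its pairs, and $W\setminus\reach(e)$ inherits the array of $W$. The cost of a step is thus proportional to the weight it reaches, up to logarithmic factors. It suffices to show that each vertex is reached $O(\log^2n)$ times.

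Group the steps into \emph{rounds}. A round begins with an instance of some size $n_0$. After each step it continues with the new instance that has more than $n_0/2$ vertices, if there is one, and otherwise it ends. Every other new instance begins a round of its own. Each vertex takes part in $O(\log n)$ rounds.

Within a round, let $F$ be the set of pairs $e$ of the current instance with $|\reach(e)|>n_0/2$. Passing to a smaller instance creates no new paths, so $F$ only shrinks. If the chosen pair is outside $F$, every reached vertex leaves the round. It remains to bound the number of steps that choose a pair in $F$.

For $e\in F$, let $Z_e$ be the tower of $e$ with more than $n_0/2$ vertices, or the empty set if there is none. After a step with $e$, the round continues with $Z_e$ or ends. Any two nonempty sets $Z_e$ and $Z_f$ intersect. By Lemma~\ref{lem:anti},
\[ \sum_{e\in F}\bigl|\{f\in F:f\subseteq Z_e\}\bigr|\ \le\ \binom{|F|}{2}. \]
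Conditioned on lying in $F$, the chosen pair is uniform in $F$. Such a step therefore at least halves $|F|$ in expectation. By Markov's inequality, with high probability $F$ is empty after $O(\log n)$ such steps. There are at most $n$ rounds, so this holds for all of them together.

Now let $M$ be any maximum matching. One Edmonds search, from all the unmatched vertices, gives the Gallai--Edmonds decomposition~\cite{LP}. Here $D$ is the set of vertices missed by some maximum matching, $A$ is the set of their neighbours outside $D$, and $C$ is the rest. Every maximum matching matches $A$ into $D$ and matches $C$ perfectly. An edge $uv$ with $u\in D$ is allowed: take a maximum matching that misses $u$ and exchange its edge at $v$ for $uv$. The only other allowed edges are those of $G[C]$, to which the first part applies.
\end{proof}

A connected graph with a perfect matching is \emph{matching covered} if all its edges are allowed. It is \emph{bicritical} if deleting any two vertices leaves a graph with a perfect matching. A \emph{brick} is a 3-connected bicritical graph.

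\begin{corollary}
Given a graph with a perfect matching, in $\Ot(m)$ time and with high probability one can find its elementary components and the canonical partition of each. One can also decide whether it is matching covered, bicritical, or a brick.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:main} gives the elementary components and the first test. Consider the subgraph induced by one component, and any pair $e$ in it. No allowed edge leaves $\ce(e)$, so $\ce(e)$ is the whole component. Similarly, its completed layout has no towers. By Theorem~\ref{thm:complete}, the classes are the maximal barriers.

By (B2), a connected graph is bicritical exactly when it is elementary and every class is a singleton. Finally, 3-connectivity can be tested in linear time~\cite{HT}.
\end{proof}

\section{Conclusion}

Given one maximum matching, the allowed edges of a general graph can be found as quickly as those of a bipartite graph, up to logarithmic factors and with a small probability of error. Contiguity provides the default paths (Lemma~\ref{lem:default}). These supply the ears and justify the ties imposed by towers. Each refinement is then a dominator computation that can be confined to its lighter parts (Lemma~\ref{lem:local}), and antisymmetry bounds the cost of the recursion (Lemma~\ref{lem:anti}).

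Two questions remain.

\subsubsection*{A deterministic algorithm}
Randomness enters in the labels of cells, in the local search and in the choice of pairs. We have not obtained a deterministic near-linear bound, and we have not tried to minimize the power of the logarithm.

\subsubsection*{Finer decompositions}
The canonical partition is the first step towards the decomposition of a matching covered graph into bricks and braces~\cite{LP}. We do not know whether that decomposition can also be computed in near-linear time.

\end{document}
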